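\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{de}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{exs}[theo]{Examples}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\qd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}[1]{\mathbf 1_{#1}}
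\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tW}{\widetilde W}

\begin{document}

\title{\textbf{Small deviations of L\'evy sheets and the discrepancy of boxes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this article, we determine up to constants the logarithm of the probability that a symmetric L\'evy sheet with $p\gs2$ parameters stays uniformly below $\eps$.
For the $\alpha$-stable sheet, its order is $\eps^{-\alpha}(\log1/\eps)^{\alpha(p-1/2)}$. The case $\alpha=2$ is the small ball conjecture for the Brownian sheet.
Like Hannebicque and Herbin \cite{HH}, we obtain the oscillations of the process from the jumps lying in a vicinity much larger than a ball. A random Riesz product shows that a positive proportion of the jumps can be picked up simultaneously.
The same statement solves Tusn\'ady's problem: the largest discrepancy of $N$ points of $\R^p$ with respect to axis-parallel boxes has order $(\log N)^{p-1/2}$.
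\end{abstract}

\tableofcontents

\bigskip

The probability that a random field stays close to zero has been studied for decades, in part because it governs questions of approximation theory (see Kuelbs and Li \cite{KL}). For a symmetric L\'evy process on $[0,1]$ with Gaussian coefficient $\sigma^2$ and L\'evy measure $\nu$, it is described by Pruitt's function
\begin{equation}\label{eq:Phi}
\Phi(\delta)=\frac{\sigma^2}{\delta^2}+\int_\R\Big(1\wedge\frac{x^2}{\delta^2}\Big)\nu(\mathrm dx).
\end{equation}
Namely, $-\log\PP(\sup|X|\ls\eps)$ has the order of $\Phi(\eps)$ (see \cite{Pruitt,AD}).

\medskip

With $p\gs2$ parameters, logarithmic corrections appear. For the Brownian sheet and $p=2$, Talagrand \cite{Tal} showed that the order is $\eps^{-2}(\log1/\eps)^3$, matching a bound of Lifshits and of Bass \cite{Bass}. For $p\gs3$, Dunker, K\"uhn, Lifshits and Linde \cite{DKLL} proved that the exponent of the logarithm is at most $2p-1$, which is the conjectured value. Bilyk, Lacey and Vagharshakyan \cite{BL,BLV} proved that it is at least $2p-2+\eta_p$ for a small $\eta_p>0$. For stable sheets, Li and Linde \cite{LL} deduced one-sided estimates from metric entropy. We know of no matching estimates for a non-Gaussian stable sheet, even when $p=2$.

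We prove (Theorem \ref{theo:main} and Corollary \ref{cor:explicit}) that for every $p\gs2$ and every symmetric L\'evy sheet such that $\sigma^2>0$ or $\nu(\R)=\infty$,
\begin{equation}\label{intro:main}
-\log\PP\Big(\sup_{t\in[0,1]^p}|X_t|\ls\eps\Big)\asymp\Phi\bigg(\frac{\eps}{(\log\Phi(\eps))^{p-1/2}}\bigg)\quad\text{as }\eps\to0^+.
\end{equation}

\medskip

There is a discrete counterpart. Let $\Delta_p(N)$ be the least number such that any $N$ points of $\R^p$ can be given signs whose sum over every axis-parallel box is at most $\Delta_p(N)$ in absolute value. Finding its order is Tusn\'ady's problem. Beck \cite{Beck} showed that $\Delta_2(N)\gs c\log N$. Matou\v sek, Nikolov and Talwar \cite{MNT} obtained $\Delta_p(N)\gs c(\log N)^{p-1}$, and Nikolov \cite{Nik} obtained $\Delta_p(N)\ls C(\log N)^{p-1/2}$. We close this gap (Corollary \ref{cor:tusnady}):
\begin{equation}\label{intro:tusnady}
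\forall p\gs2,\quad\Delta_p(N)\asymp(\log N)^{p-1/2}.
\end{equation}
This account may miss very recent preprints. In particular, we recall an announcement of the planar case of \eqref{intro:tusnady}, by a different argument, which we could not confirm. We claim no priority for that case.

\medskip

Our argument bears some resemblance to an idea of Hannebicque and Herbin \cite{HH}, who build on Jaffard \cite{Jaf}. To show that a set-indexed L\'evy process is irregular at a point, they isolate its jumps by means of thin increments. They observe that the jumps within reach fill a \emph{vicinity} of the point, which is far larger than a ball and is described by a \emph{divergence} rather than a distance. The measure of the vicinity then gives the H\"older exponent.

Here the vicinity is made of all dyadic boxes of a given volume through the point, and its measure gives the power of the logarithm. The new difficulty is that isolating one jump at a time is no longer enough: a positive proportion of them must be controlled at once.

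\medskip

In Section \ref{sec:framework}, we introduce the noises and the vicinities with which we work.

In Section \ref{sec:riesz}, we build a random test function. It is a Riesz product, as in the planar arguments of Hal\'asz \cite{Hal} and Temlyakov \cite{Tem}, but its factors are indexed by the jumps instead of the shapes of boxes. It can therefore be studied through second moments, like Kahane's multiplicative chaos \cite{Kah}.

In Section \ref{sec:separation}, we deduce that a positive proportion of the jumps cannot cancel one another (Theorem \ref{theo:separation}). This step is in the spirit of Elton's theorem \cite{Elton} and uses an inequality of Mendelson and Vershynin \cite{MV}.

In Section \ref{sec:main}, we prove \eqref{intro:main} and \eqref{intro:tusnady}. The lower bound on the probability combines Nikolov's use \cite{Nik} of a theorem of Banaszczyk \cite{Ban} with Cairoli's maximal inequality, applied to thin sets as in \cite{HH}.

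\medskip

Notations: $p\gs2$ is fixed, $\T=(0,1]^p$, $m$ is the Lebesgue measure, and $\|.\|_r$ and $\ip..$ refer to $L^r(m)$ and $L^2(m)$. We write
\[L(u)=(\log u)^{p-1/2}.\]
The letters $c,C$ denote positive constants which depend only on $p$ and may change from line to line, and $u\asymp v$ means $cv\ls u\ls Cv$. \emph{Random signs} $\omega_k$ are independent, uniform on $\{-1,1\}$, and independent of everything else.

\section{Multiparameter framework}\label{sec:framework}

We want to treat a single jump and a small piece of a L\'evy sheet in the same way. Section \ref{sub:noises} gives the moment conditions that they share. Sections \ref{sub:vicinity} and \ref{sub:systems} contain all the geometry that will be needed.

\subsection{Noises}\label{sub:noises}

A \emph{box} is a product of intervals $(a_i,b_i]\subseteq(0,1]$ with rational endpoints. Let $\E$ be the linear span of the indicators of boxes, and let $A(t)=\prod_i(0,t_i]$. The functions $\ind{A(t)}$, for rational $t\in\T$, form a basis of $\E$. So a function of such $t$ is the same thing as a linear form $Z$ on $\E$, and we put
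\[\|Z\|=\sup_{t\in\T\cap\mathbf Q^p}|Z(\ind{A(t)})|.\]
A \emph{noise} is a random linear form of finite norm. Its \emph{concentration function} is
\[Q_Z(u)=\sup_g\PP(\|Z-g\|\ls u),\]
where $g$ ranges over deterministic linear forms. Adding an independent noise to $Z$ cannot increase $Q_Z$.

A \emph{L\'evy sheet} is a noise $X$ such that $\EE e^{iX(f)}=\exp\int_\T\Psi(f)\dd m$ for all $f\in\E$, where $\Psi$ is a L\'evy--Khintchine exponent. We denote by $\sigma^2$ its Gaussian coefficient and by $\nu$ its L\'evy measure. For the usual right-continuous version of $X_t=X(\ind{A(t)})$, we have $\|X\|=\sup_{t\in[0,1]^p}|X_t|$. We refer to \cite{AMSW} for this version and for the L\'evy--It\^o decomposition.

\begin{de}[Standard noise]
A noise $Z$ is \emph{standard} if $Z$ and $-Z$ have the same law and, for all $f,g\in\E$,
\begin{equation}\label{eq:standard}
\EE\big[Z(f)^2\big]=\|f\|_2^2\quad\text{and}\quad\EE\big[Z(f)^2Z(g)^2\big]\ls3\|f\|_2^2\|g\|_2^2+\|fg\|_2^2.
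\end{equation}
\end{de}

A standard noise is centered, has covariance $\ip fg$, and satisfies
\begin{equation}\label{eq:L4}
\EE\big[Z(f)^2Z(g)^2\big]\ls4\|f\|_4^2\|g\|_4^2.
\end{equation}

\begin{exs}\label{exs:standard}\
\begin{enumerate}[$\diamond$]
\item A \emph{single jump} $Z(f)=\omega f(s)$, where $s$ is uniform in $\T$ and $\omega$ is a random sign, is standard.
\item A symmetric L\'evy sheet such that $\nu$ is carried by $[-1,1]$ and $\sigma^2+\int x^2\nu(\mathrm dx)=1$ is standard. Indeed $\int x^4\nu(\mathrm dx)\ls1$, and the cumulant formula gives
\[\EE\big[Z(f)^2Z(g)^2\big]=\|f\|_2^2\|g\|_2^2+2\ip fg^2+\|fg\|_2^2\int x^4\nu(\mathrm dx).\]
\end{enumerate}
\end{exs}

\subsection{Divergence and vicinity}\label{sub:vicinity}

A \emph{dyadic box} is a product of dyadic subintervals of $(0,1]$, open on the left. If its sides are $2^{-r_1},\dots,2^{-r_p}$, its \emph{shape} is $(r_1,\dots,r_p)$ and its \emph{level} is $r_1+\dots+r_p$. The boxes of a given shape partition $\T$. Let $\RR_l$ be the set of dyadic boxes of level $l$, and put $q_l=(l+1)^{p-1}$. The number of shapes of level $l$ lies between $q_l/(p-1)!$ and $q_l$.

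\begin{de}[Divergence, vicinity and multiplicity]
For $x,s\in\T$ and an integer $l\gs0$, define
\[\qd(x,s)=\inf\{m(R):R\text{ dyadic box},\ x,s\in R\},\qquad\V_l(x)=\{s:\qd(x,s)\ls2^{-l}\},\]
\[D_l(x,s)=\#\{R\in\RR_l:x,s\in R\}.\]
The \emph{depth} of $s$ in $\V_l(x)$ is the integer $j\gs0$ such that $\qd(x,s)=2^{-(l+j)}$.
\end{de}

The depth is defined for almost every $s\in\V_l(x)$, and $D_l(x,.)$ vanishes outside $\V_l(x)$.

\begin{lem}[Properties of the vicinity]\label{lem:vicinity}
Let $x\in\T$ and $l\gs0$.
\begin{enumerate}
\item If $s$ has depth $j$ in $\V_l(x)$, then
\begin{equation}\label{eq:multiplicity}
D_l(x,s)\ls\min\{j+1,l+1\}^{p-1}\ls(l+1)^{p-2}(j+1).
\end{equation}
\item Write $j(s)$ for the depth of $s$ in $\V_l(x)$. Then
\begin{equation}\label{eq:vicinity}
\int_{\V_l(x)}(j(s)+1)^{4p}\,e^{(j(s)+1)/2}\dd s\ls Cq_l2^{-l}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
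Let $2^{-u_i}$ be the length of the smallest dyadic interval containing $x_i$ and $s_i$, so that $\sum_iu_i=l+j$. A box counted by $D_l(x,s)$ is determined by its shape, and the integers $u_i-r_i$ are non-negative with sum $j$. This leaves at most $(j+1)^{p-1}$ shapes, out of at most $(l+1)^{p-1}$. The second inequality in \eqref{eq:multiplicity} holds because $p\gs2$.

Under $m$, the $u_i$ are independent and equal $u$ with probability $2^{-u-1}$. So the points of depth $j$ have measure at most
\[(l+j+1)^{p-1}2^{-l-j}\ls q_l2^{-l}(j+1)^{p-1}2^{-j}.\]
Since $e^{1/2}<2$, summing over $j$ gives \eqref{eq:vicinity}.
\end{proof}

\subsection{Two orthogonal systems}\label{sub:systems}

For a dyadic interval $I$, let $h_I$ take the values $1,-1$ on the halves of $I$, and let $\psi_I$ take the values $1,-1,-1,1$ on its quarters, as in \cite{Tal}. Both vanish outside $I$. For a dyadic box $R$, define $h_R$ and $\psi_R$ as tensor products. If $I\subsetneq I'$, then on each half of $I$ the function $\psi_I$ has mean zero and $\psi_{I'}$ is constant. Hence
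\begin{equation}\label{eq:orthogonal}
\ip{\psi_R}{\psi_{R'}}=m(R)\ind{R=R'}.
\end{equation}

The \emph{Haar basis} of $L^2(m)$ consists of the tensor products of the functions $1$ and $|I|^{-1/2}h_I$. Each element $e$ satisfies $|e|=m(R)^{-1/2}\ind R$ for a dyadic box $R$, its \emph{support}. The level of $e$ is that of $R$. Each box is the support of at most $2^p$ elements.

Fix an integer $n\gs0$. For $x\in\T$, let $\bar x$ be obtained by rounding each coordinate up to a multiple of $2^{-(n+2)}$, and put $A_x=A(\bar x)$. Thanks to this rounding, every integral of a noise below is a finite sum, and $\ind{A_x}$ has a finite Haar expansion.

\begin{lem}\label{lem:systems}\
\begin{enumerate}
\item For $R\in\RR_n$, the function $U_R=\int_\T h_R(x)\ind{A_x}\dd x\in\E$ satisfies
\[|U_R|\ls2^{-n}\ind R\quad\text{and}\quad\ip{\psi_R}{U_R}=8^{-p}4^{-n}.\]
\item If $e$ is an element of the Haar basis with support $R$, then $|\ip e{\ind{A_x}}|\ls m(R)^{1/2}\ind R(x)$.
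\end{enumerate}
\end{lem}

\begin{proof}
All these quantities are products over the coordinates, so we work with one interval $I$.

1. Here $|I|\gs2^{-n}$. The integral $U_I(s)=\int h_I(x)\ind{s\ls\bar x}\dd x$ is bounded by $|I|$. It vanishes for $s\notin I$, because the indicator is then constant in $x\in I$. With $u(t)=\int_0^t\psi_I$, we have
\[\ip{\psi_I}{U_I}=\int_Ih_I(x)u(\bar x)\dd x=\int_I|u(\bar x)|\dd x.\]
The function $|u|$ is affine on each cell of the grid and vanishes at both ends of $I$. So this Riemann sum equals $\int_I|u|=|I|^2/8$.

2. The case of the function $1$ is clear. The integral $\int_0^{\bar x}h_I$ is bounded by $|I|$ and vanishes unless $\bar x$ is interior to $I$. In that case $I$ is a union of cells of the grid, so $x\in I$.
\end{proof}

\section{Integration against a random Riesz product}\label{sec:riesz}

Let $Z_1,\dots,Z_N$ be independent copies of a standard noise. For $w\in L^1(m)$, put
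\begin{equation}\label{eq:Lambda}
\Lambda_w(Z)=\int_\T w(x)Z(\ind{A_x})\dd x,\quad\text{so that}\quad|\Lambda_w(Z)|\ls\|w\|_1\|Z\|.
\end{equation}
The aim of this section is to construct a random $W$, bounded in $L^1$, such that the numbers $\Lambda_W(Z_k)$ have size $L(N)/N$ and a positive bias of that size. This will hold after subtracting a term which takes few values.

\subsection{Construction of the product}

Let $n$ be the largest integer such that $q_n2^n\ls N$, and write $q=q_n$. Then $q2^n\ls N\ls2^pq2^n$. We use two parameters, a real $\gamma\in(0,1/2]$ and an integer $b\in[1,n]$. \emph{In this section, the constants do not depend on $\gamma$ or $b$.} Define
\[\kappa=\gamma(n+1)^{2-p},\qquad\rho=\Big(\frac{\kappa2^n}N\Big)^{1/2},\qquad\mu=8^{-p}\rho\,4^{-n}\,\#\RR_n.\]
Since $\#\RR_n\asymp q2^n$, we have
\begin{equation}\label{eq:parameters}
\kappa\ls\gamma,\qquad\rho^2q\asymp\kappa,\qquad\mu^2\asymp\rho^2q^24^{-n}\asymp\kappa q4^{-n},\qquad\mu\asymp\sqrt\gamma\,\frac{L(N)}N.
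\end{equation}

For $x\in\T$, let $\varphi_x=\sum_{R\in\RR_n}h_R(x)\psi_R$. We have $|\varphi_x|\ls D_n(x,.)$, so $\varphi_x$ only sees the jumps in the vicinity $\V_n(x)$. Lemma \ref{lem:vicinity} and \eqref{eq:orthogonal} give
\begin{equation}\label{eq:phi}
\|\varphi_x\|_4^4\ls Cq2^{-n}\quad\text{and}\quad|\ip{\varphi_x}{\varphi_y}|\ls2^{-n}D_n(x,y).
\end{equation}

\begin{de}[Riesz product]
With $\xi_k(x)=\rho Z_k(\varphi_x)$, define
\[W=\prod_{k=1}^N(1+\xi_k)-1\quad\text{and}\quad\tW=W-\sum_{k=1}^N\xi_k.\]
We write $W^{(k)}$ and $\tW^{(k)}$ for the same expressions with the index $k$ omitted.
\end{de}

Let us explain the scales heuristically. The vicinity of a point contains about $Nq2^{-n}\asymp q^2$ jumps, whose signed sum has order $q$. At the best of $2^{cn}$ points, that sum has order $q\sqrt n\asymp L(N)$. The product gives its weight to such points.

\begin{lem}[Moments of the product]\label{lem:moments}
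We have $\EE\|W\|_1\ls C$. Moreover, with $D=D_n(x,y)$,
\begin{equation}\label{eq:cov}
|\EE[W(x)W(y)]|\ls\kappa De^{\kappa D}\quad\text{and}\quad|\EE[\tW(x)\tW(y)]|\ls(\kappa D)^2e^{\kappa D}.
\end{equation}
The bounds \eqref{eq:cov} also hold for $W^{(k)}$ and $\tW^{(k)}$.
\end{lem}

\begin{proof}
We have $|1+u|\ls1+u+u^4$ for all real $u$. By \eqref{eq:L4}, \eqref{eq:phi} and \eqref{eq:parameters},
\[N\,\EE[\xi_1(x)^4]\ls CN\rho^4q2^{-n}=C\kappa\rho^2q\ls C.\]
Independence then gives $\EE|W(x)|\ls1+(1+C/N)^N\ls C$.

The products $\prod_{k\in S}\xi_k(x)$ and $\prod_{k\in S'}\xi_k(y)$ are orthogonal when $S\neq S'$. So the expectations in \eqref{eq:cov} are the sums of $\binom Ni\big(\rho^2\ip{\varphi_x}{\varphi_y}\big)^i$ over $i\gs1$ and over $i\gs2$. By \eqref{eq:phi}, the $i$-th term is at most $(\kappa D)^i/i!$ in absolute value. This remains true with $\binom{N-1}i$ in place of $\binom Ni$.
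\end{proof}

The choice of $\kappa$ is dictated by \eqref{eq:multiplicity}: if $y$ has depth $j$ in $\V_n(x)$, then
\begin{equation}\label{eq:subcritical}
e^{\kappa D_n(x,y)}\ls e^{(j+1)/2}.
\end{equation}
This is the growth that \eqref{eq:vicinity} can absorb.

\medskip

We now split $\Lambda_W(Z_k)$ into three parts. Let $g_x$ be the orthogonal projection of $\ind{A_x}$ on the Haar functions of level greater than $n-b$. Then
\begin{equation}\label{eq:decomposition}
\Lambda_W(Z_k)=a_k+r_k+Z_k(f_*),
\end{equation}
where
\[a_k=\Lambda_{\xi_1+\dots+\xi_N}(Z_k),\qquad r_k=\int_\T\tW(x)Z_k(g_x)\dd x,\qquad f_*=\int_\T\tW(x)(\ind{A_x}-g_x)\dd x.\]

\subsection{The linear part}

\begin{lem}\label{lem:linear}
There is $C_0\gs1$, depending only on $p$, such that $\EE[a_k]=\mu$ and $\EE[a_k^2]\ls C_0\mu^2$ for all $k$.
\end{lem}

\begin{proof}
By definition of $U_R$,
\[a_k=\rho\sum_{k'\neq k}\sum_{R\in\RR_n}Z_{k'}(\psi_R)Z_k(U_R)+\rho\sum_{R\in\RR_n}Z_k(\psi_R)Z_k(U_R).\]
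The first term is centered. By \eqref{eq:orthogonal} and Lemma \ref{lem:systems}, its second moment is
\[\rho^2(N-1)2^{-n}\sum_{R\in\RR_n}\|U_R\|_2^2\ls\kappa q4^{-n}\ls C\mu^2.\]

The second term has mean $\mu$ by Lemma \ref{lem:systems}. Let $R$ and $R'$ range over the boxes of one shape, so that $\sum_R\psi_R^2=1$. The Cauchy--Schwarz inequality and \eqref{eq:standard} give
\[\EE\Big[\Big(\sum_RZ_k(\psi_R)Z_k(U_R)\Big)^2\Big]\ls\sum_{R,R'}\EE\big[Z_k(\psi_R)^2Z_k(U_{R'})^2\big]\ls4\sum_{R'}\|U_{R'}\|_2^2\ls4\cdot4^{-n}.\]
There are at most $q$ shapes. So the second term has $L^2(\PP)$-norm at most $2\rho q2^{-n}\ls C\mu$.
\end{proof}

\subsection{The nonlinear part}

We begin with an estimate for each level. Put
\[H_l=\iint(\kappa D_n(x,y))^2e^{\kappa D_n(x,y)}\sum_{e\text{ of level }l}\big|\ip e{\ind{A_x}}\ip e{\ind{A_y}}\big|\dd x\dd y.\]

\begin{lem}\label{lem:levels}
We have $H_{n-i}\ls C\gamma4^i\mu^2$ for $0\ls i\ls n$, and $H_{n+i}\ls C\gamma2^{-i}\mu^2$ for $i\gs0$.
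\end{lem}

\begin{proof}
By Lemma \ref{lem:systems}, the sum over $e$ is at most $2^{p-l}D_l(x,y)$. The integrand vanishes unless $y\in\V_n(x)$. If $y$ has depth $j$ there, \eqref{eq:multiplicity} gives
\[D_{n-i}(x,y)\ls(i+j+1)^{p-1}\ls C2^i(j+1)^{p-1}\quad\text{and}\quad D_{n+i}(x,y)\ls(j+1)^{p-1}.\]
By \eqref{eq:subcritical} and \eqref{eq:vicinity}, we get $H_{n-i}\ls C4^i\kappa^2q4^{-n}$ and $H_{n+i}\ls C2^{-i}\kappa^2q4^{-n}$. Finally, $\kappa^2q4^{-n}\ls C\gamma\mu^2$ by \eqref{eq:parameters}.
\end{proof}

\begin{lem}[High levels]\label{lem:high}
For all $k$, $\EE[r_k^2]\ls C\gamma4^b\mu^2$.
\end{lem}

\begin{proof}
The identity $\tW=\tW^{(k)}+\xi_kW^{(k)}$ splits $r_k$ as $r_k'+r_k''$. Both $\tW^{(k)}$ and $W^{(k)}$ are independent of $Z_k$. By \eqref{eq:cov} and Lemma \ref{lem:levels},
\[\EE[(r_k')^2]=\iint\EE[\tW^{(k)}(x)\tW^{(k)}(y)]\,\ip{g_x}{g_y}\dd x\dd y\ls\sum_{l>n-b}H_l\ls C\gamma4^b\mu^2.\]

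For the other term, Lemma \ref{lem:systems} gives $|g_x(s)|\ls2^p\sum_{l>n-b}D_l(x,s)$. This vanishes outside $\V_{n-b}(x)$, and is at most $2^p(j+1)^p$ at depth $j$ in that vicinity. So $\|g_x\|_4^4\ls C2^bq2^{-n}$ by \eqref{eq:vicinity}. The Cauchy--Schwarz inequality, \eqref{eq:L4} and \eqref{eq:phi} now yield
\[\big|\EE[\xi_k(x)Z_k(g_x)\xi_k(y)Z_k(g_y)]\big|\ls C\rho^22^{b/2}q2^{-n}.\]
On the other hand, by \eqref{eq:cov}, \eqref{eq:subcritical} and Lemma \ref{lem:vicinity},
\[\iint\big|\EE[W^{(k)}(x)W^{(k)}(y)]\big|\dd x\dd y\ls C\kappa q2^{-n}.\]
Multiplying these two bounds gives $\EE[(r_k'')^2]\ls C2^{b/2}\kappa\rho^2q^24^{-n}\ls C\gamma2^{b/2}\mu^2$.
\end{proof}

The last term $Z_k(f_*)$ need not be small. However, $f_*$ is close to a set of small cardinality. Let $\mathcal H$ be the set of Haar functions of level at most $n-b$. Let $\zeta=(\zeta_e)_{e\in\mathcal H}$ be independent uniform variables on $[0,1)$, independent of the noises. With $\tau=\mu/\sqrt N$, define
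\[\forall z\in\mathbf Z^{\mathcal H},\quad f_{z,\zeta}=\tau\sum_{e\in\mathcal H}(z_e+\zeta_e)\,e.\]

\begin{lem}[Low levels]\label{lem:low}
There are a deterministic finite non-empty set $\ZZ\subseteq\mathbf Z^{\mathcal H}$ and a random $z\in\mathbf Z^{\mathcal H}$ such that, for all $k$,
\[\log\#\ZZ\ls C2^{-b/8}N,\qquad\PP(z\notin\ZZ)\ls C2^{-b/8},\qquad\EE\big[Z_k(f_*-f_{z,\zeta})^2\big]\ls C2^{-b}\mu^2.\]
\end{lem}

\begin{proof}
There are at most $2^{p-i}N$ Haar functions of level $n-i$, so $\#\mathcal H\ls C2^{-b}N$. Write $f_*=\tau\sum_{e\in\mathcal H}\beta_ee$ and put $z_e=\lceil\beta_e-\zeta_e\rceil$. Conditionally on the noises, the errors $z_e+\zeta_e-\beta_e$ are independent and uniform on $[0,1)$. Hence $f_*-f_{z,\zeta}$ is independent of the noises, and
\[\EE\big[Z_k(f_*-f_{z,\zeta})^2\big]=\EE\|f_*-f_{z,\zeta}\|_2^2\ls\tau^2\#\mathcal H\ls C2^{-b}\mu^2.\]

We have $\tau\beta_e=\int\tW(x)\ip e{\ind{A_x}}\dd x$. By \eqref{eq:cov} and Lemma \ref{lem:levels}, the sum of $\EE[\beta_e^2]$ over the level $n-i$ is at most $H_{n-i}/\tau^2\ls C4^iN$. H\"older's inequality gives
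\[\sum_{e\text{ of level }n-i}\EE|\beta_e|^{1/2}\ls(2^{p-i}N)^{3/4}(C4^iN)^{1/4}\ls C2^{-i/4}N.\]
Since $|z_e|\ls1+|\beta_e|$, summing over $i\gs b$ yields $\EE\sum_e|z_e|^{1/2}\ls C2^{-b/4}N$.

Let $\ZZ$ be the set of integer vectors such that $\sum_e|z_e|^{1/2}\ls2^{-b/8}N$. Markov's inequality gives the bound on $\PP(z\notin\ZZ)$. Finally,
\[\#\ZZ\ls\exp(2^{-b/8}N)\Big(\sum_{u\in\mathbf Z}\exp(-|u|^{1/2})\Big)^{\#\mathcal H}\ls\exp(2^{-b/8}N)\,5^{\#\mathcal H}.\qedhere\]
\end{proof}

\section{Separation criteria}\label{sec:separation}

In \cite{HH}, jumps are in generic configuration when each of them can be recovered from an increment. We need a quantitative and collective version of this notion. Section \ref{sub:criterion} gives a deterministic criterion for it, which Section \ref{sub:random} applies to the Riesz product.

\subsection{Separated families}\label{sub:criterion}

\begin{de}[Separated family]
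Let $\theta>0$. A finite family $(Z_k)_{k\in S}$ of linear forms on $\E$ is \emph{$\theta$-separated} if
\[\forall\lambda\in\R^S,\quad\Big\|\sum_{k\in S}\lambda_kZ_k\Big\|\gs\theta\sum_{k\in S}|\lambda_k|.\]
We denote by $V_\theta=V_\theta(Z_1,\dots,Z_N)$ the largest size of a $\theta$-separated subfamily of $(Z_1,\dots,Z_N)$.
\end{de}

A subfamily of a $\theta$-separated family is $\theta$-separated. By isolating the jump with the largest coefficient in a small box, one sees that $N$ unit jumps at distinct points are always $2^{-p}/N$-separated. Our goal is to gain a factor $L(N)$.

A class $\mathcal F\subseteq[-1,1]^N$ is said to \emph{$u$-shatter} $S\subseteq\{1,\dots,N\}$ if there is $v\in\R^S$ with the following property: for each $S'\subseteq S$, some $F\in\mathcal F$ satisfies $F_k\gs v_k+u$ on $S'$ and $F_k\ls v_k$ on $S\setminus S'$.

\begin{theo}[Mendelson and Vershynin {\cite[Theorem 1]{MV}}]\label{theo:MV}
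There are absolute constants $c_*,C_*>0$ such that the following holds. Let $\eta\in(0,1)$, and suppose that every set $c_*\eta$-shattered by $\mathcal F\subseteq[-1,1]^N$ has size at most $V$. Then $\mathcal F$ is covered by at most $(2/\eta)^{C_*V}$ Euclidean balls of radius $\eta\sqrt N$.
\end{theo}

Let $\chi(u)=\max\{-1,\min\{1,u\}\}$. Given $B,K>0$ and a finite non-empty set $\mathcal G\subseteq\E$, put
\[\Gamma(Z_1,\dots,Z_N)=0\vee\sup_{\|w\|_1\ls K,\ f\in\mathcal G}\ \sum_{k=1}^N\chi\Big(\frac{\Lambda_w(Z_k)-Z_k(f)}B\Big).\]

\begin{prop}\label{prop:criterion}
Let $Z_1,\dots,Z_N$ be deterministic linear forms of finite norm. Let $\eta\in(0,1)$ and $\theta=c_*\eta B/(2K)$. Then, for random signs $\omega_k$,
\[\EE\,\Gamma(\omega_1Z_1,\dots,\omega_NZ_N)\ls\eta N+\sqrt{2N\big(\log(2\#\mathcal G)+C_*\log(2/\eta)V_\theta\big)}.\]
\end{prop}

\begin{proof}
For $f\in\mathcal G$, let $\mathcal F_f$ be the class of vectors $\big(\chi((\Lambda_w(Z_k)-Z_k(f))/B)\big)_{k\ls N}$ where $\|w\|_1\ls K$.

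Suppose that $\mathcal F_f$ $c_*\eta$-shatters $S$, and let $\lambda\in\R^S$. Let $w^+$ and $w^-$ realize the subset $S'=\{k:\lambda_k\gs0\}$ and its complement. The function $\chi$ is non-decreasing and $1$-Lipschitz. So $\Lambda_{w^+-w^-}(Z_k)$ is at least $c_*\eta B$ on $S'$ and at most $-c_*\eta B$ on $S\setminus S'$. By \eqref{eq:Lambda},
\[c_*\eta B\sum_{k\in S}|\lambda_k|\ls\Lambda_{w^+-w^-}\Big(\sum_{k\in S}\lambda_kZ_k\Big)\ls2K\Big\|\sum_{k\in S}\lambda_kZ_k\Big\|.\]
Hence $\#S\ls V_\theta$.

By Theorem \ref{theo:MV}, the class $\mathcal F=\{0\}\cup\bigcup_f\mathcal F_f$ is covered by $M\ls2\#\mathcal G\,(2/\eta)^{C_*V_\theta}$ balls of radius $\eta\sqrt N$. After projection, their centers lie in $[-1,1]^N$. Since $\chi$ is odd,
\[\Gamma(\omega_1Z_1,\dots,\omega_NZ_N)=\sup_{F\in\mathcal F}\sum_k\omega_kF_k.\]
Replacing $F$ by the nearest center changes the sum by at most $\eta N$. By the usual subgaussian bound, the expected maximum over the centers is at most $\sqrt{2N\log M}$.
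\end{proof}

\subsection{Separation of independent noises}\label{sub:random}

\begin{theo}[Separation of a positive proportion]\label{theo:separation}
There are $c_1\in(0,1)$ and $N_0$, depending only on $p$, such that the following holds. If $N\gs N_0$ and $Z_1,\dots,Z_N$ are independent copies of a standard noise, then with probability at least $1-e^{-c_1N}$ they contain a $c_1L(N)/N$-separated subfamily of size at least $c_1N$.
\end{theo}

\begin{proof}
We use the objects of Section \ref{sec:riesz}, with $B=2C_0\mu$ and $\eta=1/(16C_0)$. Since $\chi(u)\gs u-u^2$, Lemma \ref{lem:linear} gives
\begin{equation}\label{eq:bias}
\EE\,\chi(a_k/B)\gs\frac1{2C_0}-\frac1{4C_0}=4\eta.
\end{equation}
We choose the remaining parameters in the following order. Each depends only on $p$.
\begin{enumerate}
\item By Lemma \ref{lem:low}, take $b$ so large that
\[\log\#\ZZ\ls\eta^2N/8,\qquad\PP(z\notin\ZZ)\ls\eta/2,\qquad\EE|Z_k(f_*-f_{z,\zeta})|\ls\eta B/2.\]
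\item By Lemma \ref{lem:high}, take $\gamma$ so small that $\EE|r_k|\ls\eta B/2$.
\item By Lemma \ref{lem:moments}, take $K$ so large that $\PP(\|W\|_1>K)\ls\eta/2$.
\item Take $N_0$ so large that $n\gs b$ and $\log2\ls\eta^2N/8$ whenever $N\gs N_0$.
\end{enumerate}

By \eqref{eq:decomposition}, \eqref{eq:bias} and the Lipschitz property of $\chi$, the sum
\[\sum_{k=1}^N\chi\Big(\frac{\Lambda_W(Z_k)-Z_k(f_{z,\zeta})}B\Big)\]
has expectation at least $3\eta N$. Take $\mathcal G=\{f_{z',\zeta}:z'\in\ZZ\}$. The sum is always at most $N$. Outside an event of probability at most $\eta$, it is also at most $\Gamma(Z_1,\dots,Z_N)$. Since $\Gamma\gs0$, we get
\[\EE\,\Gamma(Z_1,\dots,Z_N)\gs2\eta N.\]

The set $\mathcal G$ depends only on $\zeta$. The noises are symmetric, independent of one another and independent of $\zeta$. So this expectation is unchanged if each $Z_k$ is replaced by $\omega_kZ_k$. We apply Proposition \ref{prop:criterion} conditionally on the noises and on $\zeta$, and then Jensen's inequality:
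\[(\eta N)^2\ls2N\big(\eta^2N/4+C_*\log(2/\eta)\,\EE V_\theta\big).\]
Thus $\EE V_\theta\gs cN$. Moreover, $\theta=c_*\eta C_0\mu/K\gs cL(N)/N$ by \eqref{eq:parameters}.

Changing one of the $Z_k$ changes $V_\theta$ by at most $1$. The bounded differences inequality gives $\PP(V_\theta<cN/2)\ls e^{-c^2N/2}$, which concludes the proof.
\end{proof}

\begin{cor}[Anti-concentration]\label{cor:anti}
Let $Z_1,\dots,Z_N$ be as above, let $J_1,\dots,J_N\gs1$ be deterministic, and put $Z=\sum_kJ_kZ_k$. Then
\[Q_Z(cL(N))\ls2e^{-cN}.\]
\end{cor}

\begin{proof}
The noise $Z$ has the law of $\sum_k\omega_kJ_kZ_k$. Condition on the $Z_k$, and suppose that $(Z_k)_{k\in S}$ is $\theta$-separated with $\theta=c_1L(N)/N$ and $\#S\gs c_1N$. Condition also on the signs outside $S$.

Suppose that two choices of signs on $S$ put the sum in the same ball of radius $u=c_1^2L(N)/4$. If they differ in $d$ places, then $2\theta d\ls2u$, so $d\ls\#S/4$. The favourable choices therefore lie in a Hamming ball of radius $\#S/4$. By Hoeffding's inequality, it has probability at most $e^{-\#S/8}$. Hence $Q_Z(u)\ls e^{-c_1N}+e^{-c_1N/8}$.
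\end{proof}

\section{Small deviations of a L\'evy sheet}\label{sec:main}

We can now estimate the concentration function of an arbitrary L\'evy sheet. This is done in Section \ref{sub:main}. Section \ref{sub:applications} derives the formulas stated in the introduction.

\subsection{Two-sided estimate}\label{sub:main}

\begin{theo}\label{theo:main}
There are $c,C,\Phi_0>0$, depending only on $p\gs2$, such that the following holds. Let $X$ be a L\'evy sheet and let $\delta>0$ be such that $\Phi=\Phi(\delta)\gs\Phi_0$. Then
\[Q_X\big(c\,\delta L(\Phi)\big)\ls e^{-c\Phi}\qquad\text{and}\qquad Q_X\big(C\delta L(\Phi)\big)\gs e^{-C\Phi}.\]
If $X$ is symmetric, then moreover $\PP\big(\|X\|\ls C\delta L(\Phi)\big)\gs e^{-C\Phi}$.
\end{theo}

We start with two reductions. Dividing $X$ by $\delta$, we may take $\delta=1$. Next, if $X'$ is an independent copy of $X$, then $X-X'$ is a symmetric L\'evy sheet with Pruitt function $2\Phi$, and
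\[Q_X(u/2)^2\ls\PP(\|X-X'\|\ls u)\ls Q_X(u).\]
So we may suppose that $X$ is symmetric.

By the L\'evy--It\^o decomposition, $X$ is the sum of two independent sheets. The first is made of the jumps of absolute size greater than $1$. The second, denoted by $Y$, is symmetric with jumps bounded by $1$. We have
\[\Phi=\nu(|x|>1)+v,\quad\text{where}\quad v=\sigma^2+\int_{|x|\ls1}x^2\nu(\mathrm dx).\]

\paragraph{Proof of the upper bound}

Suppose first that $v\gs\Phi/2$. Let $N=\lfloor v\rfloor$ and $J=\sqrt{v/N}\gs1$. By infinite divisibility, $Y$ has the law of $\sum_{k\ls N}JZ_k$, where the $Z_k$ are independent copies of a symmetric L\'evy sheet of variance $1$ with jumps bounded by $1$. They are standard by Examples \ref{exs:standard}. Corollary \ref{cor:anti} gives
\[Q_X(cL(N))\ls Q_Y(cL(N))\ls2e^{-cN}.\]

Suppose now that $\nu(|x|>1)\gs\Phi/2$, and let $N=\lfloor\Phi/4\rfloor$. The number of large jumps is a Poisson variable, which is smaller than $N$ with probability at most $e^{-\Phi/16}$. Given their number and their absolute sizes, these jumps have independent uniform positions and independent random signs. We apply Corollary \ref{cor:anti} to $N$ of them, the rest of $X$ being conditionally independent. This gives
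\[Q_X(cL(N))\ls e^{-\Phi/16}+2e^{-cN}.\]

In both cases $N\asymp\Phi$, and the bound follows if $\Phi_0$ is large enough.\qed

\paragraph{Proof of the lower bound}

We cut $\T$ into about $\Phi$ slabs and choose a sign for each of them. The signs are provided by the following result (see also \cite{Nik}).

\begin{theo}[Banaszczyk \cite{Ban}]\label{theo:ban}
There is an absolute constant $C_B$ such that the following holds. Let $y_1,\dots,y_N$ belong to the unit ball of a Euclidean space. Let $\mathcal K$ be a symmetric convex body of standard Gaussian measure at least $1-1/(2N)$. Then there is $\omega\in\{-1,1\}^N$ such that $\sum_{k\ls j}\omega_ky_k\in C_B\mathcal K$ for all $j\ls N$.
\end{theo}

This will control the sheet on a grid. To leave the grid, we use the maxima
\[M(R)=\sup_{t\in\T\cap\mathbf Q^p}|Y(\ind{R\cap A(t)})|.\]

\begin{lem}\label{lem:cairoli}
Let $R$ be a box such that $v_R=v\,m(R)\ls1$. Then
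\[\EE[M(R)^2]\ls4^pv_R\quad\text{and}\quad\EE e^{M(R)}\ls1+C\sqrt{v_R}.\]
\end{lem}

\begin{proof}
The sheet $Y$ is centered with independent increments. Cairoli's inequality \cite[Chapter 1, Theorem 2.3.1]{Kho} gives, for every integer $j\gs2$,
\[\EE[M(R)^j]\ls\Big(\frac j{j-1}\Big)^{jp}\EE|Y(\ind R)|^j\ls4^p\,\EE|Y(\ind R)|^j.\]
The case $j=2$ is the first claim. Summing over $j$ and using $e^{|u|}-1-|u|\ls2(\cosh u-1)$, we get
\[\EE e^{M(R)}\ls1+2^p\sqrt{v_R}+2\cdot4^p\big(\EE\cosh Y(\ind R)-1\big).\]
Since $\cosh x-1\ls x^2$ on $[-1,1]$, the L\'evy--Khintchine formula gives $\EE\cosh Y(\ind R)\ls e^{v_R}\ls1+2v_R$.
\end{proof}

Let $N=\lceil\Phi\rceil$, and let $\ell$ be the least integer such that $2^\ell\gs N^2$. Put
\[I_k=\Big(\frac{k-1}N,\frac kN\Big]\quad\text{and}\quad T_k=(0,1]^{p-1}\times I_k.\]
A \emph{thin slab} is a set $\{s\in\T:s_i\in I\}$, where $i<p$ and $I$ is a dyadic interval of length $2^{-\ell}$. The \emph{grid} consists of the points of $[0,1]^p$ whose first $p-1$ coordinates are multiples of $2^{-\ell}$ and whose last coordinate is a multiple of $1/N$. For each fixed $\omega\in\{-1,1\}^N$, the noise
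\[Y^\omega(f)=\sum_k\omega_kY(f\ind{T_k})\]
has the same law as $Y$.

\medskip

\emph{Step 1: a good event.} Let $\mathcal D$ be the set of dyadic boxes of $(0,1]^{p-1}$ whose sides are all at least $2^{-\ell}$. Put $y_k=\big(Y(\ind{R\times I_k})\big)_{R\in\mathcal D}\in\R^{\mathcal D}$. Since $v\ls N$, its Euclidean norm satisfies $\EE|y_k|^2\ls(\ell+1)^{p-1}$. By Markov's inequality and Lemma \ref{lem:cairoli}, the event
\[G_k=\big\{|y_k|^2\ls4(\ell+1)^{p-1}\ \text{ and }\ M(T_k)\ls2^{p+1}\big\}\]
has probability at least $1/2$. It depends only on the restriction of $Y$ to $T_k$. So $G=\bigcap_kG_k$ has probability at least $2^{-N}$, and these restrictions remain independent conditionally on $G$.

If $T'$ is a thin slab, then $v\,m(T'\cap T_k)\ls N^{-2}$. Lemma \ref{lem:cairoli} gives $\EE[e^{M(T'\cap T_k)}-1\,|\,G_k]\ls C/N$, and therefore
\[\EE\Big[\exp\sum_kM(T'\cap T_k)\,\Big|\,G\Big]\ls C.\]
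There are at most $2pN^2$ thin slabs. By Markov's inequality, there is an event $G'\subseteq G$ of probability at least $2^{-N-1}$ on which
\begin{equation}\label{eq:thin}
\sum_kM(T'\cap T_k)\ls C\log N\quad\text{for every thin slab }T'.
\end{equation}

\emph{Step 2: on the grid.} Let $t'\in(0,1]^{p-1}$ have coordinates which are multiples of $2^{-\ell}$. The box $(0,t']$ is a disjoint union of at most $(\ell+1)^{p-1}$ elements of $\mathcal D$. Let $\pi_{t'}$ be the linear form on $\R^{\mathcal D}$ which sums the corresponding coordinates. There are $2^{\ell(p-1)}$ such forms, each of norm at most $(\ell+1)^{(p-1)/2}$. By the Gaussian tail bound, if $C$ is large enough, the set
\[\big\{y\in\R^{\mathcal D}:|\pi_{t'}(y)|\ls C(\ell+1)^{p/2}\text{ for all }t'\big\}\]
has Gaussian measure at least $1-1/(4N)$.

On $G'$, we apply Theorem \ref{theo:ban} to the intersection of this set with a large ball, and to the vectors $y_k/(2(\ell+1)^{(p-1)/2})$. We obtain $\omega$ such that
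\begin{equation}\label{eq:grid}
|Y^\omega(\ind{A(t)})|\ls C(\ell+1)^{p-1/2}\ls CL(\Phi)\quad\text{for every grid point }t.
\end{equation}

\emph{Step 3: off the grid.} Let $t\in\T$ be rational. Round its coordinates down to the grid, one at a time. The $i$-th operation removes from $A(t)$ a set which is either empty or of the form $T\cap A(\tilde t)$. Here $T$ is a thin slab if $i<p$, and one of the $T_k$ if $i=p$. The value of $Y^\omega$ on this set is bounded by \eqref{eq:thin} in the first case and by $2^{p+1}$ in the second. Together with \eqref{eq:grid}, this gives $\|Y^\omega\|\ls CL(\Phi)$.

\medskip

So $G'$ is covered by $2^N$ events, each of probability $\PP(\|Y\|\ls CL(\Phi))$. This probability is therefore at least $2^{-2N-1}$. Independently, $X$ has no large jump with probability at least $e^{-\Phi}$. Hence
\[\PP(\|X\|\ls CL(\Phi))\gs e^{-\Phi}2^{-2N-1}\gs e^{-C\Phi},\]
which completes the proof of Theorem \ref{theo:main}.\qed

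\subsection{Examples and applications}\label{sub:applications}

\subsubsection{Explicit rates}

\begin{cor}\label{cor:explicit}
Suppose that $\sigma^2>0$ or $\nu(\R)=\infty$. Then, for all small enough $\eps>0$,
\[-\log Q_X(\eps)\asymp\Phi\big(\eps/L(\Phi(\eps))\big).\]
If $X$ is symmetric, the same estimate holds for $-\log\PP(\|X\|\ls\eps)$.
\end{cor}

\begin{proof}
The function $\Phi$ is non-increasing and tends to infinity at $0$, while $\delta^2\Phi(\delta)$ is non-decreasing. Let $\delta_0=\eps/L(\Phi(\eps))$ and $\delta=a\delta_0$, where $a>0$ is fixed. The ratio $\Phi(\delta)/\Phi(\delta_0)$ lies between $1$ and $a^{-2}$. Moreover, for small $\eps$,
\[\Phi(\eps)\ls\Phi(\delta_0)\ls L(\Phi(\eps))^2\,\Phi(\eps).\]
Hence $\log\Phi(\delta)\sim\log\Phi(\eps)$, and so $\delta L(\Phi(\delta))\sim a\eps$. It remains to apply Theorem \ref{theo:main} with $a=2/c$ and with $a=1/(2C)$.
\end{proof}

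For a symmetric $\alpha$-stable sheet, $\Phi(\delta)$ is a multiple of $\delta^{-\alpha}$. We obtain the following, where the constants also depend on $\alpha$ and on the scale of the sheet.

\begin{cor}[Stable and Brownian sheets]\label{cor:stable}
Let $p\gs2$ and $0<\alpha\ls2$. The symmetric $\alpha$-stable sheet satisfies
\[-\log\PP(\|X\|\ls\eps)\asymp\eps^{-\alpha}(\log1/\eps)^{\alpha(p-1/2)}\quad\text{as }\eps\to0^+.\]
In particular, the order for the Brownian sheet is $\eps^{-2}(\log1/\eps)^{2p-1}$.
\end{cor}

When $\alpha=2$, the upper estimate on $-\log\PP$ is that of \cite{DKLL}, and the case $p=2$ is that of \cite{Tal}. Our contribution to the Brownian case is the lower estimate for $p\gs3$.

\begin{exs}\
\begin{enumerate}[$\diamond$]
\item Let $\sigma^2=0$ and $\nu(\mathrm dx)=|x|^{-3}(\log1/|x|)^{-\beta}\ind{|x|<1/2}\dd x$, where $\beta>1$. Then $\Phi(\delta)$ has order $\delta^{-2}(\log1/\delta)^{1-\beta}$, and the rate is $\eps^{-2}(\log1/\eps)^{2p-\beta}$.
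\item For the symmetric Gamma sheet, $\nu(\mathrm dx)=|x|^{-1}e^{-|x|}\dd x$ and $\Phi(\delta)$ has order $\log1/\delta$. The rate is $\log1/\eps$ in every dimension.
\end{enumerate}
\end{exs}

\subsubsection{Tusn\'ady's problem}

\begin{cor}[Discrepancy of boxes]\label{cor:tusnady}
Let $p\gs2$. For every large enough $N$, there are distinct points $s_1,\dots,s_N\in\T$ such that
\begin{equation}\label{eq:weights}
\forall\lambda\in\R^N,\quad\sup_{t\in\T}\Big|\sum_{k:\,s_k\in A(t)}\lambda_k\Big|\gs c\,(\log N)^{p-1/2}\,\frac1N\sum_{k=1}^N|\lambda_k|.
\end{equation}
Consequently, $\Delta_p(N)\asymp(\log N)^{p-1/2}$.
\end{cor}

\begin{proof}
Apply Theorem \ref{theo:separation} to $N'=\lceil N/c_1\rceil$ single jumps (Examples \ref{exs:standard}). With positive probability, $N$ of them form a $c_1L(N')/N'$-separated family. Separation does not depend on the signs of the jumps, and it forces their positions to be distinct. These positions satisfy \eqref{eq:weights}.

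Taking $\lambda\in\{-1,1\}^N$ gives $\Delta_p(N)\gs c(\log N)^{p-1/2}$. The reverse inequality is Nikolov's theorem \cite{Nik}.
\end{proof}

\begin{rem}
The estimates of Section \ref{sec:riesz} are averages over the noises. They do not give the deterministic small ball inequality for hyperbolic Haar sums studied in \cite{BL,BLV}, which would also imply the Brownian case of Corollary \ref{cor:stable}. Nor do they bound the discrepancy of an arbitrary point set with respect to the Lebesgue measure.
\end{rem}

\end{document}
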